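\documentclass[11pt,oneside]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,amscd,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{application}{Application}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\pr}{pr}
\newcommand{\cind}{\operatorname{c-ind}}
\newcommand{\C}{\mathbb C}
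\newcommand{\W}{\mathbb W}
\newcommand{\U}{\mathbb U}
\newcommand{\hG}{\widehat G}
\newcommand{\LG}[1]{{}^L#1}
\newcommand{\cB}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cR}{\mathcal R}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fg}{\mathfrak g}
\newcommand{\Phie}{\Phi_{\mathrm e}}
\newcommand{\ns}{\mathrm{ns}}

\title[Enhanced parameters in every depth]{Enhanced Langlands parameters in every depth by a reduction that commutes with parabolic induction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We lift local Langlands correspondences from depth zero to arbitrary depth, for a tame reductive group whose Weyl group has order prime to the odd residue characteristic. We normalize the reduction of representations by a Weil representation over the local field, and match this normalization with an $L$-embedding. The resulting equivalence commutes with parabolic induction and Jacquet functors on every Bernstein block.

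As an application we obtain a bijection between all irreducible representations with non-singular supercuspidal support and the non-singular rigidly enhanced parameters. It has the properties that Solleveld and Xu prove in depth zero. Its underlying parameter is canonical, and is Kaletha's on supercuspidal representations. We also treat the singular blocks whose reduction is unipotent. For the other singular blocks we reduce the problem to depth zero but do not solve it.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix a nonarchimedean local field $F$ of odd residue characteristic $p$. Fix also a connected reductive $F$-group $G$ that splits over a tame extension and satisfies $p\nmid|W_{\rm abs}(G)|$, and view it as a rigid inner twist. The representations of $G(F)$ and the enhanced parameters of $G$ both reduce to depth zero on twisted Levi subgroups, so a correspondence in depth zero can be lifted. Whether the lift behaves like a Langlands correspondence depends on how the two reductions are normalized, on $G$ and on all its Levi subgroups at once. We find normalizations that match.

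Consider a bijection $\cL_G:\pi\mapsto(\varphi_\pi,\rho_\pi)$ from a set of irreducible representations to a set of enhanced parameters, with companions $\cL_M$ for the Levi subgroups. Write $\pi(\varphi,\rho)$ and $\pi^M(\varphi,\rho)$ for the inverses. The following properties are expected.
\begin{enumerate}[label=(L\arabic*),leftmargin=*]
\item $\cL_G$ is equivariant for twisting by $H^1(W_F,Z(\hG))$.
\item The central character of $\pi$ is the one determined by $\varphi_\pi$.
\item $\pi$ is tempered if and only if $\varphi_\pi$ is bounded. It is essentially square-integrable if and only if $\varphi_\pi$ is discrete.
\item If $\pi$ has supercuspidal support $(L,\sigma)$, then $\cL_G(\pi)$ has cuspidal support $\cL_L(\sigma)$.
\item If $P=MU$ and $(\varphi,\rho^M)$ is bounded for $M$, then
$i_P\pi^M(\varphi,\rho^M)\simeq\bigoplus_\rho\Hom(\rho,\rho^M)\otimes\pi(\varphi,\rho)$.
The $\Hom$ is over the component group in $M$, and $\rho$ runs over the enhancements with the same cuspidal support as $\rho^M$.
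\item If moreover $z$ is a positive character of $M(F)$, strictly dominant for $P$, then $\pi(z\varphi,\rho^M)$ is the Langlands quotient of $i_P(z\otimes\pi^M(\varphi,\rho^M))$.
\item The multiplicities in standard representations obey the $p$-adic Kazhdan--Lusztig conjecture.
\end{enumerate}
Let $\Irr(G)_\ns$ be the set of irreducible representations whose supercuspidal support is non-singular in Kaletha's sense \cite{KalS}. Let $\Phie(G)_\ns$ be the set of enhanced parameters whose cuspidal support is trivial on $\mathrm{SL}_2(\C)$. Solleveld and Xu match the depth-zero parts of these sets, and suggest that their result should hold in every depth \cite{SX}. We prove that it does.

\begin{application}[Theorem~\ref{thm:ns}]
There are bijections $\cL_M:\Irr(M)_\ns\to\Phie(M)_\ns$, for $G$ and its Levi subgroups $M$, satisfying \textup{(L1)--(L7)}. For each $M$ the map $\pi\mapsto\varphi_\pi$ is independent of all choices and of the ambient group. On supercuspidal representations it is Kaletha's parametrization.
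\end{application}

The closest earlier result is Mishra's lift of the Solleveld--Xu bijection \cite{Mis}. It concerns one block, presented by a fixed type, fixed quotient characters and a fixed $L$-embedding, and it yields a bijection of sets. Compatibility with cuspidal support is conditional there. Temperedness, parabolic induction and agreement with Kaletha's parameters are left open. The application covers all those blocks at once, needs no such presentation, and proves these statements. In another direction, Mishra matches tame supercuspidal representations, singular ones included, with cuspidal parameters when $p$ is large \cite{MisS}. We neither use nor recover that result.

\subsection*{The reductions on the two sides}
Dat and Fintzen decompose $\Rep(G)$ into factors $\Rep^{\lambda,I}(G)$ \cite{DF}. Here $\lambda$ is a wild parameter, and $I$ specifies a twisted Levi subgroup $G^0$ dual to its centralizer. They show that each factor is equivalent to the depth-zero category $\Rep^0(G^0)$, and leave compatibility with parabolic induction for later work. For single blocks such equivalences were first obtained by Adler, Fintzen, Mishra and Ohara \cite{AFMO}. On the Galois side, an $L$-embedding $j:\LG{G^0}\to\LG G$ and a central cocycle give a bijection $\cJ$ from the tame enhanced parameters of $G^0$ onto a subset $\Phie(G)^{\lambda,I}$.

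Either reduction can be twisted by a depth-zero character, and we must tie the two twists together. Yu's generic elements make $\fg/\fg^0$ a symplectic space over $F$. A choice of $\chi$-data gives an action $\omega$ of $G^0(F)$ on its Schr\"odinger representation, and the same $\chi$-data give $j$. The pair $(\omega,j)$ is then \emph{matched} in the sense of Definition~\ref{def:matched}.

\begin{theorem}[Reduction and parabolic induction]\label{thm:red}
A matched pair determines an equivalence $\cR:\Rep^{\lambda,I}(G)\to\Rep^0(G^0)$, with inverse $\cI$. Let $P=MU$ be the parabolic subgroup defined by a cocharacter of $G^0$, and put $P^0=P\cap G^0$. The pair restricts to a matched pair for $M$, and
\[
 r_{P^0}\circ\cR\simeq\cR_M\circ r_P,\qquad i_P\circ\cI_M\simeq\cI\circ i_{P^0}.
\]
\end{theorem}

\subsection*{Lifting a correspondence}
The next theorem makes no assumption on the supercuspidal support.

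\begin{theorem}[Transfer]\label{thm:transfer}
Let $\cL^0$ be a bijection from the irreducible representations in some depth-zero blocks of $G^0$ onto a union of blocks of tame enhanced parameters, with companions on the Levi subgroups. Then the square
\[
\begin{CD}
 \Irr^{\lambda,I}(G) @>{\cL}>> \Phie(G)^{\lambda,I}\\
 @V{\cR}VV @AA{\cJ}A\\
 \Irr^0(G^0) @>{\cL^0}>> \Phie^0(G^0)
\end{CD}
\]
defines a bijection $\cL$ between the corresponding unions of blocks for $G$, with companions. It inherits each of \textup{(L2)--(L7)} from $\cL^0$.
\end{theorem}

Applied to the unipotent correspondence, this parametrizes singular blocks of positive depth as well (Corollary~\ref{cor:unip}).

\begin{remark}[The full correspondence]
One would like a bijection $\Irr(G)\to\Phie(G)$ with the properties above. We do not prove this. By Theorem~\ref{thm:transfer}, the missing ingredient lies in depth zero: it is a correspondence for the singular blocks that are not twists of unipotent ones. Our enhancements depend on the choices made in \cite{SX} and on the base points of Lemma~\ref{lem:rigid}. We prove no character identities.
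\end{remark}

\subsection*{Plan of the proofs}
The idea of passing through a Heisenberg--Weil coefficient system on the building of $G^0$ is due to Dat \cite{Dat} and Dat--Fintzen \cite{DF}. Our system consists of the vectors in one Schr\"odinger representation that are fixed by Moy--Prasad lattices. Its transition maps are therefore inclusions, and its Jacquet module is computed by taking coinvariants. Following the system along a ray in the building proves both assertions of Theorem~\ref{thm:red}.

A rank-one trace computation then identifies the system with the twisted construction of Fintzen, Kaletha and Spice \cite{FKS}. We claim no priority for such an explanation of their twist. Takaya obtains twisted Heisenberg--Weil representations from pieces of general linear and unitary type \cite{Tak}. Fintzen and Kaletha construct supercuspidal representations and types from double covers and a Fourier--Weil representation \cite{FK}. On the parameter side we use the cancellation argument of \cite{DF,Mis}.

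\section{Wild parameters and towers}\label{sec:tower}

We write $\Rep(G)$ for the category of smooth complex representations of $G(F)$. The functors $i_P$ and $r_P$ are normalized. The enlarged building is $\cB(G)$, and $A_G$ is the maximal split central torus. Let $\cO\supset\fp=\varpi\cO$ be the ring of integers and its maximal ideal. Fix a character $\psi$ of $F$ that is trivial on $\fp$ but not on $\cO$. All maximal tori of $G$ split over tame extensions.

A cocycle $b\in Z^1(W_F,Z(\hG))$ defines Langlands' character $\ch(b)$ of $G(F)$. This character is trivial on the image of $G_{\rm sc}(F)$, and has parameter $b$ on every maximal torus. We call $b$ \emph{tame} if it is trivial on the wild inertia group $P_F$. In that case $\ch(b)$ has depth zero.

\subsection{The tower}
A \emph{wild parameter} is the restriction $\lambda:P_F\to\hG$ of a parameter relevant to $G$. The following facts come from \cite[Introduction and \S2]{DF}.

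The centralizer $\hG^0=Z_{\hG}(\lambda)$ is a Levi subgroup with a tame outer action of $W_F$. The torus $S_\lambda$ dual to its cocenter has a distinguished geometric conjugacy class of embeddings into $G$. Let $\mathfrak I_\lambda$ be the set of $G(F)$-classes of the rational ones. For $\iota\in I\in\mathfrak I_\lambda$, the group $G^0=Z_G(\iota S_\lambda)$ is a twisted Levi subgroup dual to $\hG^0$. The set $\mathfrak I_\lambda$ is a torsor under
\[
 X_\lambda=\ker\bigl(H^1(F,G^0)\to H^1(F,G)\bigr),
\]
which changes $G^0$ by pure inner twisting.

The centralizers of the groups $\lambda(I_F^{r+})$ jump at real numbers $0<r_0<\dots<r_{d-1}$. They are dual to a tower $G^0\subsetneq\dots\subsetneq G^d=G$. There are bounded cocycles $\varkappa_i\in Z^1(W_F,Z(\hG^i))$, with $\varkappa_i$ trivial on $I_F^{r_i+}$ for $i<d$, whose product $\varkappa$ extends $\lambda$. Put $\phi_i=\ch(\varkappa_i)$ and $\phi=\ch(\varkappa)$. For $i<d$ the character $\phi_i$ is $G^{i+1}$-generic of depth $r_i$. In that depth it is given by $\psi\circ X_i$, for a generic $G^i$-invariant linear form $X_i$ on $\fg^i$.

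Put $s_i=r_i/2$. For $x\in\cB(G^0)$ let $J^i_x=(G^i,G^{i+1})(F)_{x,(r_i,s_i)}$ be Yu's group, and set
\[
 H_x=G^0_{x,0+}J^0_x\cdots J^{d-1}_x=G^0_{x,0+}G^1_{x,s_0}\cdots G^d_{x,s_{d-1}}.
\]
Replacing each $s_i$ by $s_i+$ gives a subgroup $H_x^+$. Yu's character $\theta_x$ of $H_x^+$ depends only on $(\lambda,\iota,x)$. By \cite[Proposition~4.1 and Theorem~9.4]{Yu},
\begin{equation}\label{eq:yu}
 \text{every element of $G(F)$ that intertwines $\theta_x$ lies in $H_xG^0(F)H_x$.}
\end{equation}

\begin{theorem}[Dat--Fintzen]\label{thm:DF}
Let $\Rep^{\lambda,I}(G)$ consist of the representations generated by their $\theta_x$-eigenvectors, for $x\in\cB(G^0)$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\Rep(G)$ is the product of the $\Rep^{\lambda,I}(G)$, with $\lambda$ taken up to conjugacy.
\item $\Rep^{\lambda,I}(G)$ is equivalent to $\Rep^0(G^0)$.
\item Let $P=MU$ be parabolic. Each pair $(\lambda_M,I_M)$ for $M$ lies over a pair $(\lambda,I)$ for $G$, and $i_P$ maps the first factor into the second. The functor $r_P$ maps $\Rep^{\lambda,I}(G)$ into the product of the factors lying over it.
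\end{enumerate}
\end{theorem}

From (ii) we use only that the two categories have the same finite number of blocks.

\subsection{Adapted parabolic subgroups}\label{sec:adapted}
Let $v$ be an $F$-cocharacter of $G^0$. Let $P=P(v)=MU$ be the parabolic subgroup of $G$ in which $U$ has the positive weights, and let $\bar U$ be the opposite radical. We call $P$ \emph{adapted}. Intersecting with $G^0$ gives $P^0=M^0U^0$.

The groups $M^i=M\cap G^i$ and the restricted characters form the tower of a pair $(\lambda_M,I_M)$ over $(\lambda,I)$. If $M^i=M^{i+1}$ we absorb $\phi_i$ into $\phi_{i+1}$, which changes none of the objects below. Conversely, every pair over $(\lambda,I)$ arises in this way after conjugating $P$ by an element of $G(F)$. Indeed, an embedding in $I_M$ restricts to an embedding in $I$, whose image lies in $M$ and so commutes with $A_M$.

Choose a rational inner product on the cocharacters of a maximal torus, invariant under the Weyl and Galois groups. It turns a multiple of $v$ into a cocharacter $\hat v$ of $Z(\widehat M^0)^{W_F}$. The centralizers of $\hat v$ in $\LG{G^0}$ and $\LG G$ are $\LG{M^0}$ and $\LG M$.

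\part{Representations}

\section{Weil actions and matched $L$-embeddings}

\subsection{Kudla's splitting}
Let $\W$ be a symplectic space over $F$. Its Heisenberg group is $\W\times F$, with product $(u,a)(u',a')=(u+u',a+a'+\frac12\langle u,u'\rangle)$. Let $(\varrho,\cS)$ be the smooth irreducible representation with central character $\psi$. A \emph{Weil action} of a group acting symplectically on $\W$ is a smooth unitary action $\omega$ on $\cS$ such that $\omega(g)\varrho(u)\omega(g)^{-1}=\varrho(gu)$. Two Weil actions differ by a character. For a lattice $\Lambda$ put $\Lambda^\perp=\{u:\langle u,\Lambda\rangle\subset\fp\}$. If $\Lambda\subset\Lambda^\perp$, write $\cS^\Lambda$ for the space of vectors fixed by $\varrho(\Lambda)$.

Let $\Sigma$ be a finite Galois set with a free equivariant involution $\alpha\mapsto-\alpha$. Suppose that $\W\otimes F^{\rm sep}$ is equivariantly graded by $\Sigma$, with degree $\alpha$ paired to degree $-\alpha$. Then $\W$ is a skew-Hermitian space over the \'etale algebra $E$ of equivariant maps $\Sigma\to F^{\rm sep}$. Let $E_0$ be the fixed algebra of the involution. A set of $\chi$-data on $\Sigma$ is the same as a character $\chi$ of $E^\times$ extending the quadratic character of $E/E_0$. We take $\chi$ unitary.

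The Schr\"odinger representation of the doubled space $\W^\square=\W\oplus\W^-$ is $\cS\otimes\cS^\vee$. Let $\ell$ be its trace functional and $\Delta\subset\W^\square$ the diagonal. By \cite[Theorem~3.1]{Kud}, the unitary group of $\W^\square$ has a Weil action $\omega^\square$ such that
\begin{equation}\label{eq:kudla}
 \ell\circ\omega^\square(g)=\chi(\det g|_\Delta)\,\bigl|\det g|_\Delta\bigr|_E^{1/2}\,\ell
 \qquad\text{whenever }g\Delta=\Delta .
\end{equation}
It is unique, because the stabilizer of $\Delta$ surjects onto the abelianization. On $\mathrm U(\W)\times1$ it has the form $\omega_\chi\otimes1$, and this defines the Weil action $\omega_\chi$.

\begin{lemma}\label{lem:kudla}
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $\zeta$ is a character of $E^\times/E_0^\times$, then $\omega_{\chi\zeta}(g)=\zeta(y)\omega_\chi(g)$, where $y/\bar y=\det g$.
\item $\omega_\chi$ is a tensor product over the orbits of $\pm\mathrm{Gal}$ in $\Sigma$. For a finer grading with algebra $E'$, it restricts to the action attached to the inflated data $\chi\circ N_{E'/E}$.
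\item Suppose that $\Sigma=\Sigma_+\sqcup-\Sigma_+$ with $\Sigma_+$ Galois stable, and let $\W=\U\oplus\bar\U$ be the resulting polarization. Then $\omega_1$ is the natural unitary action on $C_c^\infty(\bar\U)$.
\item If $\chi^4=1$, a pro-$p$ subgroup that stabilizes a self-dual lattice $\Lambda$ acts trivially on the line $\cS^\Lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (a)--(c) the proposed action, formed on the doubled space, satisfies \eqref{eq:kudla}. For (c), note that $\ell$ is integration over a subspace, so the stabilizer of $\Delta$ scales it by positive numbers.

For (d) we may work in the doubled space. Kudla's formula shows that the action takes values in $\mu_8$ times the metaplectic double cover. Since $p$ is odd, this cover splits over the stabilizer of a self-dual lattice, by the operators that fix the corresponding line \cite[Ch.~2, II.10]{MVW}. The subgroup therefore acts on the line through $\mu_8$, hence trivially.
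\end{proof}

\subsection{Matched pairs}
Return to the tower. Let $\W_i$ be the sum of the nonzero weight spaces of $Z(G^i)^\circ$ in $\fg^{i+1}$. Extend $X_i$ by zero on $\W_i$, and give $\W_i$ the form $\langle u,u'\rangle=X_i([u,u'])$. The group $G^0$ acts symplectically on the orthogonal sum $\W=\bigoplus_{i<d}\W_i$. For $x\in\cB(G^0)$ put
\[
 \Lambda_x=\bigoplus_i\W_{i,x,s_i+},\qquad \cS_x=\cS^{\Lambda_x}.
\]
By genericity $\Lambda_x^\perp=\bigoplus_i\W_{i,x,s_i}$. The space $\cS_x$ is the Heisenberg representation attached to the finite symplectic space $\Lambda_x^\perp/\Lambda_x\simeq H_x/H_x^+$.

Let $S\subset G^0$ be a maximal torus and $\chi$ a set of $\chi$-data on the roots of $S$ in $G$. The roots outside $G^0$ grade $\W$, so we obtain a Weil action $\omega_{S,\chi}$ of $S(F)$. We also obtain the Langlands--Shelstad embeddings $j^0_{S,\chi}:\LG S\to\LG{G^0}$ and $j_{S,\chi}:\LG S\to\LG G$ \cite[\S2.6]{LS}. Two embeddings that agree on $\widehat S$ have a quotient in $H^1(W_F,\widehat S)$.

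\begin{definition}\label{def:matched}
Let $\omega$ be a Weil action of $G^0(F)$. Let $j:\LG{G^0}\to\LG G$ be an $L$-embedding that extends $\hG^0\subset\hG$ and is the identity on $P_F$. The pair $(\omega,j)$ is \emph{matched} if, for all $S$ and $\chi$, the character $\omega/\omega_{S,\chi}$ of $S(F)$ has parameter $(j\circ j^0_{S,\chi})/j_{S,\chi}$.
\end{definition}

It suffices to test one $\chi$ for each $S$. Indeed, with the conventions of \cite[\S\S4.6 and 5.2]{Kal19}, multiplying $\chi$ by $\zeta$-data twists a Langlands--Shelstad embedding by the parameter of a character $\zeta_S$. The contribution of the roots of $G^0$ cancels in the quotient. The contribution of the other roots is the character in Lemma~\ref{lem:kudla}(a).

\begin{proposition}\label{prop:matched}
Matched pairs exist. If $(\omega,j)$ is one, the others are the pairs $(\ch(b)\omega,bj)$ with $b\in Z^1(W_F,Z(\hG^0))$ bounded and tame. For every matched pair, $G^0_{x,0+}$ acts trivially on $\cS_x$.
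\end{proposition}
\begin{proof}
Grade $\W$ by the rays spanned by the weights of $Z(G^0)^\circ$. On this set choose $\chi$-data with $\chi^4=1$, which is possible and makes them tame because $p$ is odd. The group $G^0$ preserves the grading, so $\omega_\chi$ is a Weil action of $G^0(F)$.

Kaletha attaches to the same data a tame embedding $j_\chi$. He proves that $j_\chi\circ j^0_{S,\tilde\chi}=j_{S,\tilde\chi}$ whenever $\tilde\chi$ is inflated from $\chi$ on the roots outside $G^0$ \cite[\S\S6.1--6.2]{KalL}. For such $\tilde\chi$, Lemma~\ref{lem:kudla}(b) gives $\omega_\chi|_{S(F)}=\omega_{S,\tilde\chi}$. Thus $(\omega_\chi,j_\chi)$ is matched.

Twisting by $b$ clearly preserves matching. If $(\omega',j')$ is also matched, then $j'=bj$ for a tame central cocycle $b$. The characters $\omega'/\omega$ and $\ch(b)$ agree on every maximal torus, hence everywhere. In particular $b$ is bounded.

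Finally, $G^0_{x,0+}$ acts trivially on $\Lambda_x^\perp/\Lambda_x$. It therefore acts on $\cS_x$ by scalars, and it stabilizes a self-dual lattice containing $\Lambda_x$. For $\omega_\chi$ the scalars are trivial by Lemma~\ref{lem:kudla}(d), and $\ch(b)$ has depth zero.
\end{proof}

\subsection{Restriction to a Levi subgroup}
Let $P=P(v)$ be adapted. Decompose $\W=\W_M\oplus\U\oplus\bar\U$ according as the weight of $v$ is zero, positive or negative. Then $\cS=\cS^M\otimes C_c^\infty(\bar\U)$, where $\cS^M$ is the Schr\"odinger representation for $\W_M$. Define a Weil action $\omega_M$ of $M^0(F)$ by requiring that $\omega$ be the tensor product of $\omega_M$ and the natural unitary action.

Evaluation at $0\in\bar\U$ gives a map $\pr:\cS\to\cS^M$, which is the projection onto the $\U$-coinvariants. It satisfies
\begin{equation}\label{eq:pr}
 \pr\circ\,\omega(mu)=\left|\det\nolimits_{\U}m\right|^{1/2}\omega_M(m)\circ\pr
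 \qquad(m\in M^0(F),\ u\in U^0(F)).
\end{equation}
For $m$ this follows from the definition. The group $U^0(F)$ acts trivially on $\U^\perp/\U$, so it acts on the coinvariants by a smooth character. That character is invariant under the contraction $v(\varpi)$, and is therefore trivial.

The embedding $j$ fixes $\hat v$, so it restricts to $j_M:\LG{M^0}\to\LG M$.

\begin{proposition}\label{prop:levi}
If $(\omega,j)$ is matched for $G$, then $(\omega_M,j_M)$ is matched for $M$.
\end{proposition}
\begin{proof}
Let $S\subset M^0$ be a maximal torus. The sign of $v$ splits the roots outside $M$ into two Galois stable halves, so we may take $\chi$ trivial on them. The embeddings $j_{S,\chi}$ and $j^0_{S,\chi}$ are then the ones for $M$ and $M^0$, followed by the Levi inclusions. By Lemma~\ref{lem:kudla}(b),(c), $\omega_{S,\chi}$ is the tensor product of its analogue for $M$ and the natural action. Hence both quotients in Definition~\ref{def:matched} are the same for $M$ as for $G$.
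\end{proof}

\section{The reduction functor}

Fix a matched pair. Yu's special isomorphism \cite[\S11]{Yu} gives a canonical homomorphism
\[
 \mathrm{sp}_x:J^i_x\longrightarrow(\W_{i,x,s_i}\times\cO)/(\W_{i,x,s_i+}\times\fp).
\]
It can be computed over the splitting field of any maximal torus of $G^0$ whose building contains $x$. There it sends $\exp Y$ to $(Y,0)$ for each root vector $Y$ in $\W_i$. It sends $g\in G^i_{x,r_i}$ to $(0,X_i(\log g))$, where $\log$ is the Moy--Prasad isomorphism.

Let $G^0_{[x]}$ be the stabilizer in $G^0(F)$ of the image of $x$ in the reduced building of $G$. Define an action of $G^0_{[x]}H_x$ on $\cS_x$ by
\[
 \kappa_x(g)=\phi(g)\omega(g)\quad(g\in G^0_{[x]}),\qquad
 \kappa_x(k)=\varrho(\mathrm{sp}_x(k))\prod_{m>i}\phi_m(k)\quad(k\in J^i_x).
\]
With G\'erardin's finite Weil representation \cite{Ger} in place of $\omega$, these formulas define Yu's representation \cite[\S4]{Yu}. The quotient of $\omega$ by that representation is a character $\delta_x$ of $G^0_{[x]}$. It is trivial on $G^0_{x,0+}=G^0(F)\cap H_x$ by Proposition~\ref{prop:matched}. Hence $\kappa_x$ is a representation. Its restriction $\eta_x$ to $H_x$ is the unique irreducible representation containing $\theta_x$.

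For $V\in\Rep(G)$ put
\[
 \cV_x=\Hom_{H_x}(\eta_x,V).
\]
An element $g\in G^0(F)$ maps $\cV_x$ to $\cV_{gx}$ by $g\cdot f=g\circ f\circ(\phi(g)\omega(g))^{-1}$. The group $G^0_{x,0+}$ acts trivially on $\cV_x$.

Say that $y$ is \emph{near} $x$ if $G^k_{x,t+}\subset G^k_{y,t+}\subset G^k_{y,t}\subset G^k_{x,t}$ for all $k$ and all $t\in\{0,s_i,r_i\}$. We ask for the same inclusions of Lie algebra lattices, and over a tame splitting field. All points in a small neighbourhood of $x$ are near $x$. For such $y$ we have $\Lambda_x\subset\Lambda_y$, and so $\cS_y\subset\cS_x$.

\begin{lemma}\label{lem:near}
If $y$ is near $x$, restriction to $\cS_y$ is an isomorphism $\cV_x^{G^0_{y,0+}}\to\cV_y$.
\end{lemma}
\begin{proof}
We have $J^i_y\subset J^i_x$ and $H_y\subset K:=G^0_{y,0+}H_x$. Compute $\mathrm{sp}_x$ and $\mathrm{sp}_y$ with one torus whose building contains both points. The description above shows that the inclusion $\cS_y\subset\cS_x$ is $H_y$-equivariant. It induces a map $\operatorname{ind}_{H_y}^K\eta_y\to\kappa_x|_K$, which is surjective because $\eta_x$ is irreducible.

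The group $H_x\cap H_y$ contains $H_x^+$, and its image in $\Lambda_x^\perp/\Lambda_x$ contains $\Lambda_y^\perp/\Lambda_x$. Thus
\[
 [K:H_y]=[H_x:H_x\cap H_y]\le[\Lambda_x^\perp:\Lambda_y^\perp]=\dim\cS_x/\dim\cS_y ,
\]
and the map is an isomorphism. Since $\cV_x^{G^0_{y,0+}}=\Hom_K(\kappa_x,V)$, the lemma follows from Frobenius reciprocity.
\end{proof}

These identifications are transitive and $G^0(F)$-equivariant. The group $G^0_{x,0+}$ is constant on a facet, and facets are convex, so $x\mapsto\cV_x$ is constant on each facet. We obtain an equivariant coefficient system on the building. The space on the facet of $y$ is the space of $G^0_{y,0+}$-invariants in the space on any of its faces.

By \cite{Lan}, taking $G^0_{x,0+}$-invariants is an equivalence from $\Rep^0(G^0)$ onto the category of such systems. This defines an exact functor
\begin{equation}\label{eq:R}
 \cR:\Rep(G)\longrightarrow\Rep^0(G^0),\qquad(\cR V)^{G^0_{x,0+}}=\cV_x .
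\end{equation}
By Theorem~\ref{thm:DF}(i), it is faithful on $\Rep^{\lambda,I}(G)$ and zero on the other factors. It commutes with twisting by unramified characters of $G(F)$. We write $e_x$ for averaging over $G^0_{x,0+}$ in $\cR V$.

\begin{lemma}[Change of choices]\label{lem:choices}
Another choice of $\psi$, of the $\varkappa_i$ and $X_i$, and of the matched pair replaces $(\cR,\varkappa j)$ by $(\ch(b)^{-1}\otimes\cR,\,b\varkappa j)$, for a bounded tame cocycle $b\in Z^1(W_F,Z(\hG^0))$.
\end{lemma}
\begin{proof}
Rescaling $\psi$ and the $X_i$ inversely changes nothing, so fix $\psi$. Use primes for the second choice. The cocycle $\varkappa'/\varkappa$ is tame.

Let $\alpha$ be a root in $\W_i$. The leading term of $X_i(H_\alpha)$ is determined by the values of $\phi$ on the norms of the coroot in depth $r_i$, because the other $\phi_m$ are trivial there. Hence $X_i'(H_\alpha)/X_i(H_\alpha)$ is a principal unit. Define an operator $a$ on $\W$ by $\langle u,u'\rangle'=\langle au,u'\rangle$. It commutes with $G^0$ and acts on the root spaces of each maximal torus by these principal units. Its square root, given by the binomial series, is a $G^0$-equivariant isometry between the two forms. This isometry preserves the root gradings and the lattices $\Lambda_x$, and is the identity on $\Lambda_x^\perp/\Lambda_x$. Use it to identify the two Schr\"odinger representations. By Proposition~\ref{prop:matched}, we then have $\phi'\omega'=\ch(b)\phi\omega$ and $\varkappa'j'=b\varkappa j$ with $b$ bounded and tame.

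It remains to see that $\eta_x'=\eta_x$. The group $H_x$ is generated by $G^0_{x,0+}$ and the images of the analogues of $J^i_x$ in $G^{i+1}_{\rm sc}(F)$. On the first group $\phi'=\phi$. On the others the $\phi_m$ with $m>i$ are trivial, and $\mathrm{sp}_x$ depends only on the leading terms of the $X_i(H_\alpha)$.
\end{proof}

\section{Jacquet modules and the equivalence}

\subsection{Moving along a ray}
Let $P=P(v)$ be adapted and let $x\in\cB(M^0)$. Let $x_t$ be the translate of $x$ by $tv$, oriented so that the groups $H_{x_t}\cap U$ increase with $t$. We abbreviate the subscript $x_t$ to $t$. There are Iwahori decompositions \cite[\S4.3]{KY}
\[
 H_t=(H_t\cap U)\,H^M\,(H_t\cap\bar U),
\]
where $H^M$ is the group $H_x$ for $M$. The groups $H_t\cap U$ exhaust $U(F)$, and the groups $H_t\cap\bar U$ shrink to $1$. For $t<t'$ we have
\begin{equation}\label{eq:ray}
 H_t\cap U\subset H_{t'}^+,\qquad H_{t'}\cap\bar U\subset H_t^+ .
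\end{equation}

The group $H_t\cap U$ acts on $\cS_t$ through $\varrho(\Lambda_t^\perp\cap\U)$, and similarly for $\bar U$. Hence $\pr$ identifies the $(H_t\cap U)$-coinvariants of $\eta_t$ with the irreducible representation $\eta_x^M$ of $H^M$. Every $f\in\cV_t$ therefore induces a map
\[
 \bar f\in\Hom_{H^M}(\eta^M_x,V_U),
\]
characterized by the condition that $\bar f\circ\pr$ is $f$ followed by $V\to V_U$.

For $t\le t'\le t''$ we have $G^0_{t',0+}\subset G^0_{t'',0+}G^0_{t,0+}$. The maps $e_{t'}:\cV_t\to\cV_{t'}$ thus form a direct system.

\begin{lemma}\label{lem:ray}
\begin{enumerate}[label=\textup{(\alph*)}]
\item Let $f\in\cV_t$, $t'\ge t$ and $f'=e_{t'}f$. Then $\overline{f'}=\bar f$ and $\im f'\subset\C[H_{t'}]\im f$.
\item The maps $f\mapsto\bar f$ induce an isomorphism $\varinjlim_t\cV_t\to\Hom_{H^M}(\eta_x^M,V_U)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) For $t\le t'\le t''$ we have $H_{t'}\subset H_{t''}H_t$, so the assertion is transitive. We may therefore assume that one of $x_t$, $x_{t'}$ is near the other.

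If $x_t$ is near $x_{t'}$, then $f'$ extends $f$ to $\cS_{t'}=\C[H_{t'}]\cS_t$. Both claims follow.

If $x_{t'}$ is near $x_t$, then $G^0_{t',0+}=(G^0_{t',0+}\cap U)G^0_{t,0+}$. So $f'$ is the restriction to $\cS_{t'}$ of the average of $u\cdot f$ over $u\in G^0_{t',0+}\cap U$. This gives the claim about images. It also gives $\overline{f'}=\bar f$, by \eqref{eq:pr} and the triviality of $\phi$ on $U^0(F)$.

(b) Let $E_t$ denote averaging over $H_t\cap U$ in $V$. Suppose that $\bar f=0$. Then $E_{t'}\im f=0$ for large $t'$. The group $H^M(H_{t'}\cap\bar U)\subset H_t$ preserves $\im f$. By (a),
\[
 E_{t'}\im f'\subset E_{t'}\C[H_{t'}]\im f=E_{t'}\im f=0 .
\]
So $f'$ kills the nonzero space of $(H_{t'}\cap U)$-invariants in $\cS_{t'}$. Since $\eta_{t'}$ is irreducible, $f'=0$.

For surjectivity, lift a given map to an $H^M$-map $f_0:\eta_x^M\to V$. Take $t$ so large that $H_t\cap\bar U$ fixes $\im f_0$. Avoiding a discrete set of values, we may also assume that $\Lambda_t^\perp$ and $\Lambda_t$ have the same intersection with $\U\oplus\bar\U$. Then $H_t\cap U$ and $H_t\cap\bar U$ act trivially on $\cS_t$. By the Iwahori decomposition, the average of $f_0\circ\pr$ over $H_t$ is $E_t\circ f_0\circ\pr$. This element of $\cV_t$ induces the given map.
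\end{proof}

\begin{proposition}\label{prop:jacquet}
There is a natural isomorphism $r_{P^0}\circ\cR\simeq\cR_M\circ r_P$ of functors on $\Rep(G)$, where $\cR_M$ is formed with $\omega_M$.
\end{proposition}
\begin{proof}
Put $V^0=\cR V$. Lemma~\ref{lem:ray}(b) also applies to the trivial tower of $G^0$ and the representation $V^0$. By \eqref{eq:R} the two direct systems coincide. For every $x\in\cB(M^0)$ we obtain an isomorphism
\[
 (V^0_{U^0})^{M^0_{x,0+}}\xrightarrow{\ \sim\ }\Hom_{H^M}(\eta^M_x,V_U)=\cR_M(V_U)^{M^0_{x,0+}},
\]
which sends the class of $f\in\cV_t$ to $\bar f$.

Suppose that $y\in\cB(M^0)$ is near $x$. Translating by powers of $v(\varpi)$ shows that $y_t$ is near $x_t$ for arbitrarily large $t$. The map $\pr$ commutes with the inclusions $\cS_{y_t}\subset\cS_{x_t}$. Hence our isomorphisms commute with the transition maps of the two coefficient systems.

By \eqref{eq:pr}, $\overline{m\cdot f}=|\det_\U m|^{-1/2}\,m\cdot\bar f$ for $m\in M^0(F)$. Therefore $V^0_{U^0}\simeq|\det_\U|^{-1/2}\otimes\cR_M(V_U)$. Since $\delta_P=\delta_{P^0}|\det_\U|$ on $M^0(F)$, this is the assertion for the normalized functors.
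\end{proof}

\subsection{Proof of Theorem~\ref{thm:red}}
Put $\Pi^0_x=\cind_{G^0_{x,0+}}^{G^0(F)}1$ and $\Pi_x=\cind_{H_x}^{G(F)}\eta_x$. By \eqref{eq:R} we have $\Hom(\Pi_x^0,\cR V)=\Hom(\Pi_x,V)$. The $\Pi_x^0$ are projective generators of $\Rep^0(G^0)$. So $\cR$ has a left adjoint $\cI$, and $\cI\Pi_x^0=\Pi_x$.

\begin{lemma}\label{lem:end}
If $x$ is a rational point, then $\cI:\End(\Pi_x^0)\to\End(\Pi_x)$ is bijective.
\end{lemma}
\begin{proof}
Take $V=\Pi_x$, so that $\End(\Pi_x)=\cV_x$, and let $f\in\cV_x$ be the canonical embedding. The algebra $\End(\Pi_x^0)$ has a basis indexed by the double cosets $G^0_{x,0+}gG^0_{x,0+}$. The basis vector for $g$ maps to $e_x(g\cdot f)$. By Mackey's formula and \eqref{eq:yu}, $\cV_x$ is the direct sum of subspaces indexed by the double cosets $H_xgH_x$ with $g\in G^0(F)$.

Fix $g$. Since $x$ is rational, there is a cocharacter $v$ of $G^0$ whose ray runs from $x_0=gx$ to $x_t=x$, with $t>0$. (If $gx=x$, take $v=0$.) Three observations finish the proof.

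First, the summand for $g$ has dimension at most one. It is the space of $(H_0\cap H_t)$-maps $\eta_t\to\eta_0$. By \eqref{eq:ray}, such a map factors through the $(H_t\cap\bar U)$-coinvariants of $\eta_t$, and takes values in the $(H_0\cap U)$-invariants of $\eta_0$. Both are irreducible under $H^M$.

Second, $e_x(g\cdot f)$ is a nonzero element of that summand. It lies in the summand by the statement about images in Lemma~\ref{lem:ray}(a). The image of $g\cdot f$ generates a direct summand of $\Pi_x|_{P(F)}$, namely the compact induction of $\eta_0$ from $H_0\cap P$. The $U$-coinvariants of this summand form the compact induction of $\eta^M$ from $H^M$. Thus $\overline{g\cdot f}\ne0$, and $e_x(g\cdot f)\neq0$ by the same lemma.

Third, distinct double cosets of $G^0_{x,0+}$ give distinct double cosets of $H_x$. If $g'\in G^0(F)\cap H_xgH_x$, then
\[
 g'g^{-1}\in H_tH_0=(H_t\cap U)\,H^M\,(H_0\cap\bar U).
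\]
The factorization in $UM\bar U$ is unique, and is preserved under conjugation by the torus $\iota S_\lambda$. So all three factors lie in $G^0$, and $g'g^{-1}\in G^0_{x,0+}G^0_{gx,0+}$.
\end{proof}

Each depth-zero block of $G^0$ has a progenerator $Q$ that is a direct summand of $\Pi_x^0$ for a rational point $x$ \cite{MP}. Then $\cI Q$ is finitely generated and projective, and $\End(\cI Q)=\End(Q)$ by Lemma~\ref{lem:end}. This ring has no nontrivial central idempotent, so $\cI Q$ lies in a single block of $\Rep^{\lambda,I}(G)$.

As $\cR$ is faithful on $\Rep^{\lambda,I}(G)$, the objects $\cI Q$ generate that category. The resulting map on blocks is therefore surjective. By Theorem~\ref{thm:DF}(ii) it is bijective. Each $\cI Q$ is thus a progenerator of its block, and $\cI$ and $\cR$ are inverse equivalences.

Propositions~\ref{prop:levi} and~\ref{prop:jacquet} give the statements about $M$ and $r_P$. Apply the latter to $-v$ and take left adjoints. Bernstein's second adjunction gives $i_P\circ\cI_M\simeq\cI\circ i_{P^0}$. \qed

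\begin{corollary}\label{cor:temp}
Let $\pi\in\Rep^{\lambda,I}(G)$ be irreducible. It is tempered if and only if $\cR\pi$ is. It is essentially square-integrable, respectively supercuspidal, if and only if $\cR\pi$ is so and $A_{G^0}=A_G$.
\end{corollary}
\begin{proof}
We use Casselman's criterion \cite[\S\S III.1--III.2]{Wal}. The representation $\pi$ is tempered if and only if, for every $F$-cocharacter $v$ of $G$, the eigenvalues of $v(\varpi)$ on $r_{P(v)}\pi$ have absolute value at most $1$. It is square-integrable modulo the center if and only if, in addition, the inequality is strict for noncentral $v$.

By Theorem~\ref{thm:DF}(iii) and \S\ref{sec:adapted}, $r_{P(v)}\pi$ is a direct sum of pieces. Each is obtained by conjugating $v$ into $G^0$ and forming $\cI_M(r_{P^0}\cR\pi)$. Conversely, every cocharacter of $G^0$ gives such a piece. The functor $\cI_M$ multiplies the eigenvalues of $v(\varpi)$ by the unitary scalar $(\phi\omega_M)(v(\varpi))$. This proves the first assertion, and also the second when $A_{G^0}=A_G$.

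If $A_{G^0}\ne A_G$, choose $v$ central in $G^0$ but not in $G$. The Jacquet modules of $\pi$ for $v$ and $-v$ are then nonzero, and they have eigenvalues of reciprocal absolute value. No twist of $\pi$ can be square-integrable or supercuspidal.
\end{proof}

\section{Comparison with the twisted Yu construction}

The twisted Yu construction multiplies G\'erardin's representation by a sign character $\epsilon_x$ of $G^0_{[x]}$. We recall the facts we need from \cite[Definition~3.1, Theorem~3.4 and \S4.2]{FKS}.

Let $S\subset G^0$ be a maximal torus whose building contains $x$. On $S(F)\cap G^0_{[x]}$ one has $\epsilon_x=\epsilon_\sharp\epsilon_f\epsilon_\flat$. The first two factors are products over the orbits of $\pm\mathrm{Gal}$ on the roots outside $G^0$.
\begin{itemize}
\item An asymmetric or unramified symmetric orbit contributes $\sgn\alpha(\gamma)$ to $\epsilon_\sharp(\gamma)$ if it occurs in $\Lambda_x^\perp/\Lambda_x$. Here $\sgn$ is the quadratic character of $k_\alpha^\times$ or of its norm-one subgroup, respectively.
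\item A ramified symmetric orbit contributes the toral invariant $f_\alpha$ to $\epsilon_f(\gamma)$ if $\alpha(\gamma)\equiv-1$. This is the value of the quadratic character of $F_\alpha/F_{\pm\alpha}$ at $c_\alpha=[Y_\alpha,\bar Y_\alpha]/H_\alpha$, where $Y_\alpha$ is a root vector over $F_\alpha$.
\end{itemize}
Put $a_\alpha=X_i(H_\alpha)$ for a root $\alpha$ in $\W_i$. Let $\chi'$ be the $\chi$-data of \cite[(4.7.2)]{Kal19}. They are trivial on asymmetric roots and unramified quadratic on unramified symmetric roots. On ramified symmetric roots they are tame, and $\chi'_\alpha(2a_\alpha)$ is the Langlands constant $\lambda_{F_\alpha/F_{\pm\alpha}}(\psi\circ\tr)$.

There is a second set of $\chi$-data, $\chi''$. It is inflated from data of order dividing $4$ on the weights of $Z(G^i)^\circ$ in $\W_i$, and $\chi''=\chi'\zeta$ with $\zeta_S=\epsilon_\flat$. Kaletha's parameter for a non-singular elliptic pair $(S,\theta)$ is $j_{S,\chi''}\circ\varphi_\theta$, where on the roots of $G^0$ one uses the unramified $\chi$-data \cite{KalS}.

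\begin{lemma}\label{lem:trace}
Let $E/E_0$ be a quadratic extension of fields that are finite and separable over $F$, and put $\psi_0=\psi\circ\tr_{E_0/F}$. Let $\W=E$ with $\langle u,u'\rangle=\tr_{E/F}(\beta u\bar u')$, where $\bar\beta=-\beta$. Let $\Lambda\subset\Lambda^\perp$ be an $\cO_E$-lattice. Suppose that $\gamma\bar\gamma=1$ and that $\gamma-1$ is a unit. Then the trace of $\omega_\chi(\gamma)$ on $\cS^\Lambda$ is a positive multiple of $\lambda_{E/E_0}(\psi_0)\,\chi(\beta(\gamma-1))$.
\end{lemma}
\begin{proof}
The vectors $\mathbf e=(1,1)$ and $\mathbf f=-(2\beta)^{-1}(1,-1)$ form a hyperbolic basis of $\W^\square$. Realize $\cS\otimes\cS^\vee$ on $C_c^\infty(E)$ by sending $\xi$ to the function $y\mapsto\ell(\varrho(y\mathbf f)\xi)$. In this model:
\begin{itemize}
\item $\ell$ is evaluation at $0$;
\item $n(t)=\left(\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right)$ acts as multiplication by $\psi_0(ty\bar y)$;
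\item $w=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ acts as $\lambda_{E/E_0}(\psi_0)$ times a Fourier transform \cite[Proposition~1.3]{JL}.
\end{itemize}
The projector onto $\cS^\Lambda$ becomes a positive multiple of the characteristic function of $\beta\Lambda$. The required trace is the value at $0$ of its image under $(\gamma,1)$.

The matrix of $(\gamma,1)$ has bottom row $\bigl(\beta(1-\gamma),\frac12(1+\gamma)\bigr)$. It therefore equals $n(t)\operatorname{diag}(a,\bar a^{-1})\,w\,n(t')$ with
\[
 \bar a^{-1}=\beta(\gamma-1),\qquad t'=\frac{1+\gamma}{2\beta(1-\gamma)} .
\]
By \eqref{eq:kudla}, the trace is a positive multiple of
\[
 \chi(a)\,\lambda_{E/E_0}(\psi_0)\int_{\beta\Lambda}\psi_0(t'y\bar y)\,dy .
\]
For $y=\beta u$ the integrand is $\psi(\frac12\langle cu,u\rangle)$, where $c=-\beta t'$ lies in $\cO_E$. It equals $1$ for $u\in\Lambda$. Finally $\chi(a)=\chi(\bar a^{-1})$.
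\end{proof}

\begin{proposition}\label{prop:FKS}
The Weil action $\omega=\omega_{\chi''}$ of $G^0(F)$ belongs to a matched pair, and for it $\delta_x=\epsilon_x$ at every $x$. Thus $\kappa_x$ is the representation used in the twisted Yu construction.
\end{proposition}
\begin{proof}
Compare $\omega$ with the action $\omega_\chi$ from the proof of Proposition~\ref{prop:matched}, using a common refinement of the two gradings. By Lemma~\ref{lem:kudla}(a),(b), they differ by a depth-zero character pulled back from a tame torus. Such a character is $\ch(b)$ for a tame $b$, which proves the first claim.

Both $\delta_x$ and $\epsilon_x$ come from the image of $G^0$ in the adjoint group, so we may assume that $G$ is adjoint. A topologically unipotent element stabilizes a self-dual lattice $\Lambda\supset\Lambda_x$. It fixes $\cS^\Lambda$ in G\'erardin's representation, and also in $\omega$ by Lemma~\ref{lem:kudla}(d). So both characters are trivial on such elements.

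By the topological Jordan decomposition, as in the proof of \cite[Lemma~3.5]{FKS}, it now suffices to compare them on the bounded part of each torus $S$ as above. There $\omega=\epsilon_\flat\,\omega_{S,\chi'}$ by Lemma~\ref{lem:kudla}(a),(b). We must show that $\omega_{S,\chi'}$ is G\'erardin's representation times $\epsilon_\sharp\epsilon_f$, and we may treat one orbit of roots at a time.

For an asymmetric orbit, Lemma~\ref{lem:kudla}(c) gives the permutation action on a Lagrangian subspace of $\Lambda_x^\perp/\Lambda_x$. G\'erardin's action is its twist by the sign of the determinant \cite[Theorem~2.4]{Ger}. This sign is $\sgn\alpha(\gamma)$ when the space is nonzero.

A symmetric orbit spans a space as in Lemma~\ref{lem:trace}, with $E=F_\alpha$ and $\beta=a_\alpha c_\alpha$. Let $\Lambda$ be its intersection with $\Lambda_x$. Then $\Lambda^\perp/\Lambda$ has length at most one over $\cO_E$. The principal units of norm one act trivially on $\cS^\Lambda$, so we may assume that $\alpha(\gamma)-1$ is a unit.

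Suppose that $E/E_0$ is unramified, and let $\fp_{E_0}^n$ be the conductor of $\psi_0$. The trace in Lemma~\ref{lem:trace} has sign $(-1)^{n+\operatorname{ord}\beta}$. This is $+1$ exactly when $\Lambda=\Lambda^\perp$. G\'erardin's trace is $1$ in that case, and is $-\sgn\alpha(\gamma)$ otherwise \cite[\S4]{Ger}. The quotient is the factor of $\epsilon_\sharp$.

Suppose that $E/E_0$ is ramified. Then $\beta$ and the different of $E/E_0$ both have odd valuation. So $\Lambda^\perp/\Lambda$ has even length, and $\Lambda=\Lambda^\perp$. On the line $\cS^\Lambda$ the element $-1$ acts by
\[
 \lambda_{E/E_0}(\psi_0)\,\chi'_\alpha(-2\beta)
 =\lambda_{E/E_0}(\psi_0)\,\chi'_\alpha(2a_\alpha c_\alpha)^{-1}=f_\alpha .
\]
This is the factor of $\epsilon_f$.
\end{proof}

\part{Parameters}

\section{Wild reduction of enhanced parameters}

Let $Z$ be a finite central subgroup through which the rigid structure of $G$ is defined \cite{Kal16,Dil}. A superscript $+$ denotes the preimage in the dual group of $G/Z$. The rigid structure corresponds to a character $\zeta_G$ of $C_G=\pi_0((Z(\hG)^{W_F})^+)$. An element of $\Phie(G)$ is a class of pairs $(\varphi,\rho)$. Here $\varphi:W_F\times\mathrm{SL}_2(\C)\to\LG G$ is a relevant parameter, and $\rho$ is an irreducible representation of $\pi_0(Z_{\hG}(\varphi)^+)$ on which $C_G$ acts by $\zeta_G$. The subset $\Phie^0(G)$ consists of the pairs that are trivial on $P_F$. Cuspidal support is that of \cite{AMS}, in the rigid form used in \cite{SX}.

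\begin{lemma}\label{lem:rigid}
For each $\lambda$ one can give the groups $G^0$ rigid structures whose characters $\zeta_I$, for $I\in\mathfrak I_\lambda$, run exactly once through the characters of $C_{G^0}$ that pull back to $\zeta_G$. For a Levi subgroup $M$ of $G$, the induced structures on the groups $M^0$ have the same property relative to $\zeta_M$.
\end{lemma}
\begin{proof}
Fix one embedding $\iota$. The inner twist defining $G$ can be modified so that it carries a quasi-split twisted Levi subgroup onto $G^0$ \cite[Lemma~6.4]{KalL}. The rigid cocycle then takes values in that subgroup. This rigidifies $G^0$, with a character $\zeta_I$ that pulls back to $\zeta_G$.

Twisting by $\alpha\in X_\lambda$ gives a rigid structure for the class $\alpha I$, with character $\alpha\zeta_I$. By Kottwitz duality, $X_\lambda$ is the group of characters of $C_{G^0}$ that are trivial on $C_G$. This proves the first claim.

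The maps $C_G\to C_M$ and $C_{G^0}\to C_{M^0}$ are surjective. The character $\zeta_{I_M}$ of the Levi subgroup $M^0\subset G^0$ is therefore the unique one that pulls back to $\zeta_I$, and it pulls back to $\zeta_M$ on $C_M$. Uniqueness shows that $I_M\mapsto\zeta_{I_M}$ is equivariant for $X_{\lambda_M}$. An equivariant map of torsors is bijective.
\end{proof}

If $\varphi|_{P_F}=\lambda$, then $Z(\hG^0)^{W_F}$ is central in $Z_{\hG}(\varphi)$, so $C_{G^0}$ acts on $\rho$ by a character. Let $\Phie(G)^{\lambda,I}$ consist of the classes of pairs for which this character is $\zeta_I$. By Lemma~\ref{lem:rigid}, these sets partition $\Phie(G)$. The next proposition is essentially the Galois-side reduction of \cite{Mis}. We include the short proof.

\begin{proposition}\label{prop:J}
The formula $\cJ(\varphi_0,\rho)=(\varkappa\cdot(j\circ\varphi_0),\rho)$ defines a bijection $\cJ:\Phie^0(G^0)\to\Phie(G)^{\lambda,I}$. Write $\varphi=\varkappa\cdot(j\circ\varphi_0)$.
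\begin{enumerate}[label=\textup{(\alph*)}]
\item $\varphi$ is bounded if and only if $\varphi_0$ is. It is discrete if and only if $\varphi_0$ is discrete and $A_{G^0}=A_G$.
\item If $(\varphi_0,\rho)$ has cuspidal support $(L^0,t_0)$, then $(\varphi,\rho)$ has cuspidal support $(L,\cJ_L(t_0))$, where $L=Z_G(A_{L^0})$. The map $\cJ$ carries blocks onto blocks.
\end{enumerate}
\end{proposition}
\begin{proof}
Two extensions of $\lambda$ differ pointwise by elements of $\hG^0$, and the image of $\mathrm{SL}_2(\C)$ lies in $\hG^0$. So every $\varphi$ extending $\lambda$ is $\varkappa\cdot(j\circ\varphi_0)$ for a unique tame $\varphi_0$. An element of $\hG$ that conjugates one such $\varphi$ to another centralizes $\lambda$. It thus lies in $\hG^0$ and commutes with $\varkappa$. Hence the conjugacy classes correspond, and
\begin{equation}\label{eq:cent}
 Z_{\hG}(\varphi)=Z_{\hG^0}(\varphi_0),\qquad Z_{\hG}(\varphi(W_F))=Z_{\hG^0}(\varphi_0(W_F)).
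\end{equation}
This gives the bijection.

The first part of (a) holds because $\varkappa$ and $j$ are bounded. A parameter is discrete when the identity component of its centralizer is $Z(\hG)^{W_F,\circ}$. This torus has dimension $\dim A_G$ and lies in $Z(\hG^0)^{W_F,\circ}$. The second part now follows from \eqref{eq:cent}.

Cuspidal support is computed in the preimage of the second group in \eqref{eq:cent}. That computation is the same for $G$ and $G^0$. It produces a quasi-Levi subgroup with a cuspidal pair, and a correcting cocharacter of its connected center. Let $A$ be the image of this connected center in $\hG$. The two supporting Levi subgroups are the centralizers of $A$ in $\LG{G^0}$ and in $\LG G$. Since $t_0$ is discrete, $A=Z(\widehat L^0)^{W_F,\circ}$. Taking $v$ generic in $A_{L^0}$ identifies the second centralizer with $\LG L$, and the support with $\cJ_L(t_0)$.

The torus $A$ surjects onto the unramified character tori of both $L$ and $L^0$. An element that conjugates two supports with wild restriction $\lambda$ lies in $\hG^0$. So inertial classes correspond as well.
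\end{proof}

\part{The correspondence}

\section{Transfer from depth zero}

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
Put $\cL=\cJ\circ\cL^0\circ\cR$. It is a bijection between unions of blocks, by Theorem~\ref{thm:red} and Proposition~\ref{prop:J}. Let $M$ be a Levi subgroup and $(\lambda_M,I_M)$ a pair over $(\lambda,I)$. Fix a conjugation as in \S\ref{sec:adapted}, and on this factor put $\cL_M=\cJ_M\circ\cL^0_{M^0}\circ\cR_M$, using the pair $(\omega_M,j_M)$. The properties to be checked are invariant under conjugation, so we may take all parabolic subgroups to be adapted.

(L2) Twisting the matched pair by $b$ multiplies both central characters by $\ch(b)$. We may therefore use the pair $(\omega_\chi,j_\chi)$ of Proposition~\ref{prop:matched}. The center of $G$ acts trivially on $\W$, so $\omega_\chi$ is trivial on it. The central character of $\pi$ is thus $\phi$ times that of $\cR\pi$, restricted to $Z(G)(F)$.

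The central character of a parameter is defined by embedding $G$ in a group $\tilde G$ with connected center, lifting the parameter, and projecting to $\LG{Z(\tilde G)}$. The embedding $j_\chi$ is built from Tits lifts and coroots of $\hG$. So it lifts to $\tilde G$ and commutes with that projection. The character attached to $\varkappa\cdot(j_\chi\circ\varphi_0)$ is therefore $\phi$ times the one attached to $\varphi_0$.

(L3) Compare Corollary~\ref{cor:temp} with Proposition~\ref{prop:J}(a).

(L4) Let $\pi$ be a subquotient of $i_P\sigma$, with $\sigma$ supercuspidal on $L$. By Corollary~\ref{cor:temp}, $\cR_L\sigma$ is supercuspidal and $A_{L^0}=A_L$. By Theorem~\ref{thm:red}, $\cR\pi$ is a subquotient of $i_{P^0}\cR_L\sigma$. Now apply (L4) for $\cL^0$ and Proposition~\ref{prop:J}(b).

(L5) We have $i_P\pi^M(\varphi,\rho^M)\simeq\cI\,i_{P^0}\pi^{M^0}(\varphi_0,\rho^M)$. By \eqref{eq:cent}, the component groups for $G$ and $M$ are those for $G^0$ and $M^0$. If $\Hom(\rho,\rho^M)\neq0$, then $C_{G^0}$ acts on $\rho$ by $\zeta_I$. The condition on cuspidal supports corresponds by Proposition~\ref{prop:J}(b). So the two formulas have the same terms.

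(L6) View $z$ as an element of $Z(\widehat M)^{W_F,\circ}\subset Z(\widehat M^0)$. The roots of the dual of $U^0$ are among those of the dual of $U$, so $z$ is strictly dominant for $P^0$. Both $\cR_M$ and $\cJ_M$ commute with twisting by $z$. Thus $\cR$ carries the standard representation in (L6) to the corresponding one for $G^0$, and it preserves irreducible quotients.

(L7) By the last step, $\cR$ preserves the multiplicities in standard representations. The conjecture computes them from equivariant intersection complexes on the space of monodromy operators with a fixed infinitesimal character $\mu$. This space is an eigenspace of Frobenius in the Lie algebra of $Z_{\hG}(\mu(I_F))$, and the group acting on it is $Z_{\hG}(\mu)^+$. Both centralizers lie in $\hG^0$, where $\varkappa$ is central. So the space, the group and the labels are the same for $G$ and for $G^0$.
\end{proof}

\section{Non-singular and unipotent reduced support}

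We use the following form of \cite[Theorem~1 and Proposition~10.7]{SX}. For every rigid inner twist $G^0$ there is a bijection $\Irr^0(G^0)_\ns\to\Phie^0(G^0)_\ns$, with companions on the Levi subgroups, that satisfies (L2)--(L7). It is equivariant for twisting by tame cocycles. Its underlying parameter is canonical, and is Kaletha's on supercuspidal representations.

\begin{theorem}\label{thm:ns}
The Solleveld--Xu correspondences for the groups $G^0$ lift to bijections
\[
 \cL_M:\Irr(M)_\ns\xrightarrow{\ \sim\ }\Phie(M)_\ns
\]
for $G$ and its Levi subgroups $M$, and these satisfy \textup{(L1)--(L7)}. For each $M$ the map $\pi\mapsto\varphi_\pi$ is independent of all choices and of the ambient group. On supercuspidal representations it is Kaletha's parametrization.
\end{theorem}
\begin{proof}
\emph{Independence of choices.} By Lemma~\ref{lem:choices} and tame equivariance, the composite $\cJ\circ\cL^0\circ\cR$ does not depend on $\psi$, the $\varkappa_i$, the $X_i$ or the matched pair. Its underlying parameter is canonical, because that of $\cL^0$ is. By Proposition~\ref{prop:levi}, the data induced on $M$ are one admissible choice for $M$. Hence $\varphi_\pi$ for $M$ does not depend on $G$.

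\emph{Supercuspidal representations.} Let $\pi\in\Rep^{\lambda,I}(G)$ be irreducible and supercuspidal. We may use the matched pair of Proposition~\ref{prop:FKS}. By Corollary~\ref{cor:temp} and \cite{MP}, $A_{G^0}=A_G$ and $\cR\pi=\cind_{G^0_{[x]}}^{G^0(F)}\tau$ for a vertex $x$ and a cuspidal $\tau$. The definition of $\cR$ gives
\[
 \Hom_{G^0_{[x]}}(\tau,\cV_x)=\Hom_{G^0_{[x]}H_x}(\kappa_x\otimes\tau,V).
\]
So $\pi$ is compactly induced from $\kappa_x\otimes\tau$. By Proposition~\ref{prop:FKS}, it is the twisted Yu representation attached to our tower and $\cR\pi$.

Two Yu data for $\pi$ agree up to conjugation and refactorization \cite{HM}, \cite[\S3.5]{Kal19}. Our characters, like those of a Howe factorization, are trivial on the simply connected covers. The depth-zero parts of two such data therefore differ by a character trivial on the image of $G^0_{\rm sc}(F)$. It follows that $\pi$ is non-singular if and only if $\cR\pi$ is.

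In that case let $\cR\pi$ belong to the pair $(S,\theta_0)$. Then $\pi$ belongs to $(S,\theta_0\phi)$, and $\varphi_0=j^0_{S,\chi''}\circ\varphi_{\theta_0}$. Since $\omega|_{S(F)}=\omega_{S,\chi''}$, matching gives $j\circ j^0_{S,\chi''}=j_{S,\chi''}$. Therefore
\[
 \varphi_\pi=\varkappa\cdot(j\circ\varphi_0)=j_{S,\chi''}\circ\varphi_{\theta_0\phi},
\]
which is Kaletha's parameter. The same argument applies to every Levi subgroup.

\emph{Bijectivity.} The functor $\cR$ respects supercuspidal support, as we saw in proving (L4). By the previous step it maps the non-singular irreducible representations of $\Rep^{\lambda,I}(G)$ onto $\Irr^0(G^0)_\ns$. By Proposition~\ref{prop:J}(b), $\cJ$ maps $\Phie^0(G^0)_\ns$ onto the non-singular part of $\Phie(G)^{\lambda,I}$. The pairs $(\lambda,I)$ index partitions of both sides, by Theorem~\ref{thm:DF}(i) and Lemma~\ref{lem:rigid}, and the same is true for $M$. The union over these pairs is the required bijection. Theorem~\ref{thm:transfer} gives (L2)--(L7).

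\emph{Twisting.} Let $b\in Z^1(W_F,Z(\hG))$. If $b$ is tame, then $\cR$ and $\cJ$ commute with twisting by $b$, and so does $\cL^0$. Every $b$ is the product of a bounded cocycle and a tame one, so we may assume that $b$ is bounded. The wild parameter $b\lambda$ has the same tower as $\lambda$, with $\varkappa_d$ replaced by $b\varkappa_d$. For these data $\cR(\ch(b)\otimes\pi)$ is the original $\cR\pi$, and $\cJ$ is multiplied by $b$.

Thus (L1) holds once we use the same rigid structures and depth-zero correspondences for $\lambda$ and $b\lambda$. This can be done consistently. If $b\lambda$ is conjugate to $\lambda$, then $b(P_F)$ lies in $Z(\hG)\cap\hG_{\rm der}$. That group has order prime to $p$, so $b$ is tame.
\end{proof}

By Proposition~\ref{prop:FKS}, $\cR$ sends a block with an ambient-twisted type to the block of its depth-zero part. So every block in the application of \cite{Mis} is covered by Theorem~\ref{thm:ns}. Composing $\cR$ with \cite[Theorem~2]{SX} also identifies the finite-length representations in each non-singular block with the finite-length modules over the Hecke algebra of the reduced parameter block.

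\begin{corollary}[Unipotent reduced support]\label{cor:unip}
Let $\mathfrak s$ be a Bernstein block of $G$. Suppose that $\cR(\mathfrak s)$ is the twist of a unipotent block of $G^0$ by $\ch(b)$, for a tame $b$. Then there is a bijection from $\Irr(G)^{\mathfrak s}$ onto a block of $\Phie(G)$ that satisfies \textup{(L2)--(L4)} and \textup{(L6)}.
\end{corollary}
\begin{proof}
Absorb the bounded part of $b$ into the matched pair, so that $\cR(\mathfrak s)$ is unipotent. Solleveld constructs a correspondence with the stated properties for the unipotent representations of any connected reductive group, and it matches blocks with blocks \cite[Theorems~1 and~7.3]{Sol}. He uses rigid structures defined through $Z(G^0_{\rm der})$. Passing to another rigid structure on the same group only twists the enhancements by characters, compatibly with Levi subgroups and cuspidal support \cite[\S6]{Kal18}, \cite[\S5.4]{DS}. Now apply Theorem~\ref{thm:transfer}.
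\end{proof}

\section{An unramified twist and a singular family}

\begin{example}[A twist that types do not detect]
Let $E/F$ be unramified quadratic, and let $\chi$ be the unramified quadratic character of $E^\times$. Take the split group $G=\mathrm{SO}_5$ and $G^0=\mathrm U(1,1)$. Then $\W=E^2\oplus\bigwedge_E^2E^2$. For the Borel subgroup of $G^0$ we have $M^0=E^\times$ and $M=\mathrm{GL}_2$. Here $\U=E$, on which $M^0$ acts by multiplication.

By Lemma~\ref{lem:kudla}, the action $\omega_M$ induced from $\omega_\chi$ is $\chi$ times the action that the same $\chi$-data define for $\mathrm{GL}_2$ alone. The character $\chi$ is trivial on compact subgroups. It is nontrivial on $F^\times$, so it does not extend to $\mathrm U(1,1)$. If this twist is omitted, the reductions for $G$ and $M$ do not commute with parabolic induction. By Proposition~\ref{prop:levi}, restricting $j_\chi$ to $\LG{M^0}$ produces the same twist. The two cancel in $\varphi_\pi$.
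\end{example}

\begin{example}[Singular blocks of $E_8$]
Let $G$ be split of type $E_8$, with $p>7$. Let $G^0$ be the centralizer of an unramified elliptic torus in a root $\mathrm{SL}_2$. Its derived group is split of type $E_7$, and a positive-depth character of its cocenter is generic. Consider the blocks of $G^0$ supported on unipotent supercuspidal representations of Levi subgroups of type $D_4$ or $E_6$. They lift to blocks of $G$ of positive depth whose support is proper and singular. These blocks lie outside the non-singular range of \cite{SX,Mis}, and Corollary~\ref{cor:unip} parametrizes all their irreducible representations.
\end{example}

\begin{thebibliography}{AFMO}
\bibitem[AFMO]{AFMO} J.~D. Adler, J.~Fintzen, M.~Mishra and K.~Ohara, \emph{Reduction to depth zero for tame $p$-adic groups via Hecke algebra isomorphisms}, arXiv:2408.07805.
\bibitem[AMS]{AMS} A.-M. Aubert, A.~Moussaoui and M.~Solleveld, \emph{Generalizations of the Springer correspondence and cuspidal Langlands parameters}, Manuscripta Math. \textbf{157} (2018).
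\bibitem[Dat]{Dat} J.-F. Dat, \emph{Equivalences of tame blocks for $p$-adic linear groups}, Math. Ann. \textbf{371} (2018).
\bibitem[DF]{DF} J.-F. Dat and J.~Fintzen, \emph{Parametrization and reduction to depth zero of $\overline{\mathbb Z}[1/p]$-blocks of tame $p$-adic groups}, arXiv:2602.12333.
\bibitem[Dil]{Dil} P.~Dillery, \emph{Rigid inner forms over local function fields}, Adv. Math. \textbf{430} (2023).
\bibitem[DS]{DS} P.~Dillery and D.~Schwein, \emph{A stacky generalized Springer correspondence and rigid enhancements of $L$-parameters}, arXiv:2308.11752.
\bibitem[FK]{FK} J.~Fintzen and T.~Kaletha, \emph{Supercuspidal representations and types via double covers and the Fourier--Weil representation}, arXiv:2611.31396.
\bibitem[FKS]{FKS} J.~Fintzen, T.~Kaletha and L.~Spice, \emph{A twisted Yu construction, Harish-Chandra characters, and endoscopy}, Duke Math. J. \textbf{172} (2023); arXiv:2106.09120.
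\bibitem[G\'er]{Ger} P.~G\'erardin, \emph{Weil representations associated to finite fields}, J. Algebra \textbf{46} (1977).
\bibitem[HM]{HM} J.~Hakim and F.~Murnaghan, \emph{Distinguished tame supercuspidal representations}, Int. Math. Res. Pap. (2008).
\bibitem[JL]{JL} H.~Jacquet and R.~P. Langlands, \emph{Automorphic forms on $\mathrm{GL}(2)$}, Lecture Notes in Math. 114, Springer, 1970.
\bibitem[Ka1]{Kal16} T.~Kaletha, \emph{Rigid inner forms of real and $p$-adic groups}, Ann. of Math. \textbf{184} (2016).
\bibitem[Ka2]{Kal18} T.~Kaletha, \emph{Rigid inner forms vs isocrystals}, J. Eur. Math. Soc. \textbf{20} (2018).
\bibitem[Ka3]{Kal19} T.~Kaletha, \emph{Regular supercuspidal representations}, J. Amer. Math. Soc. \textbf{32} (2019).
\bibitem[Ka4]{KalL} T.~Kaletha, \emph{On $L$-embeddings and double covers of tori over local fields}, arXiv:1907.05173v2.
\bibitem[Ka5]{KalS} T.~Kaletha, \emph{Supercuspidal $L$-packets}, arXiv:1912.03274v2.
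\bibitem[KY]{KY} J.-L. Kim and J.-K. Yu, \emph{Construction of tame types}, in Representation Theory, Number Theory, and Invariant Theory, Springer, 2017.
\bibitem[Kud]{Kud} S.~S. Kudla, \emph{Splitting metaplectic covers of dual reductive pairs}, Israel J. Math. \textbf{87} (1994).
\bibitem[Lan]{Lan} T.~Lanard, \emph{Equivalence of categories between coefficient systems and systems of idempotents}, Represent. Theory \textbf{25} (2021).
\bibitem[LS]{LS} R.~P. Langlands and D.~Shelstad, \emph{On the definition of transfer factors}, Math. Ann. \textbf{278} (1987).
\bibitem[Mi1]{Mis} M.~Mishra, \emph{Comparing $p$-adic representations and Langlands parameters by reduction to depth zero}, arXiv:2611.40645.
\bibitem[Mi2]{MisS} M.~Mishra, \emph{Local Langlands correspondence for tame supercuspidal representations}, arXiv:2605.05201.
\bibitem[MVW]{MVW} C.~M\oe glin, M.-F. Vign\'eras and J.-L. Waldspurger, \emph{Correspondances de Howe sur un corps $p$-adique}, Lecture Notes in Math. 1291, Springer, 1987.
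\bibitem[MP]{MP} A.~Moy and G.~Prasad, \emph{Jacquet functors and unrefined minimal $K$-types}, Comment. Math. Helv. \textbf{71} (1996).
\bibitem[Sol]{Sol} M.~Solleveld, \emph{On unipotent representations of ramified $p$-adic groups}, arXiv:1912.08451.
\bibitem[SX]{SX} M.~Solleveld and Y.~Xu, \emph{Hecke algebras and local Langlands correspondence for non-singular depth-zero representations}, Forum Math. Sigma \textbf{14} (2026), e51.
\bibitem[Tak]{Tak} Y.~Takaya, \emph{Characteristic-free approaches around Yu's construction}, arXiv:2605.03638.
\bibitem[Wal]{Wal} J.-L. Waldspurger, \emph{La formule de Plancherel pour les groupes $p$-adiques (d'apr\`es Harish-Chandra)}, J. Inst. Math. Jussieu \textbf{2} (2003).
\bibitem[Yu]{Yu} J.-K. Yu, \emph{Construction of tame supercuspidal representations}, J. Amer. Math. Soc. \textbf{14} (2001).
\end{thebibliography}
\end{document}
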